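\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[left=3cm,top=2.5cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=red]{hyperref}

\newcommand{\Hs}{\mathcal H^2}
\newcommand{\R}{\mathbb R}
\newcommand{\To}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\tS}{\tilde\Sigma}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{rems*}{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Convergence of volume preserving mean curvature flows]{Convergence of volume preserving mean curvature flows in the flat torus and in analytic three-manifolds}
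\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E10. Secondary 53A10, 32B20}
\keywords{Volume preserving mean curvature flow, \L ojasiewicz inequality, necks, higher multiplicity}

\begin{abstract}
We prove that every smooth volume preserving mean curvature flow with infinite lifetime in the flat torus \(\To^3\), or in any closed real analytic three-manifold, converges to a unique surface of constant mean curvature. No stability, closeness to an equilibrium or curvature bound is assumed. The proof rests on a \L ojasiewicz inequality which holds for all embedded surfaces of bounded area and genus, including those with pinching necks and collapsing sheets. We also obtain uniqueness of the long time limit for mean curvature flows of bounded genus through singularities, and curvature bounds for embedded minimal surfaces of bounded area and genus, in every analytic metric.
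\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let \(M\) be a closed Riemannian three-manifold, the model case being the flat torus \(\To^3\). Smooth sets \(E_t\subset M\) move by the \emph{volume preserving mean curvature flow} (VMCF) when the outer normal velocity of \(\partial E_t\) is
\[
V_t=\bar H_t-H_t .
\]
Here \(H_t\) denotes the mean curvature and \(\bar H_t\) its mean value. This is the \(L^2\)-gradient flow of the perimeter at fixed volume, and its equilibria have constant mean curvature. A solution may break down in finite time. If it does not, the basic question is whether it settles down to an equilibrium.

In \(\R^n\) the bounded equilibria are unions of equal balls. Convergence was proved by Huisken \cite{Hu} for convex data and by Escher and Simonett \cite{ES} near a ball. In low dimensions general data have been studied by means of quantitative forms of the Alexandrov theorem, see \cite{JN,JMPS,JMOS,AJJ}. In \(\To^3\) there is no classification of the equilibria, and the existing theory is local. Building on the work of Acerbi, Fusco, Julin and Morini \cite{AFJM}, Niinikoski \cite{Ni} proved in \(\To^3\) and \(\To^4\) that a VMCF starting \(H^3\)-close to a strictly stable set converges to a translate of that set. De Gennaro, Diana, Kubin and Kubin \cite{DDKK} obtained such a result in all dimensions. See also \cite{DK} for the Mullins--Sekerka flow.

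For analytic metrics, strict stability can be replaced by the \L ojasiewicz--Simon inequality \cite{Si83}, provided that the flow subconverges smoothly and with multiplicity one. However, the decay of the perimeter only yields times at which \(\|H_t-\bar H_t\|_{L^2}\) is small. At such times the surface can contain small necks, and several sheets can approach the same limit. For the usual mean curvature flow, Chen and Sun \cite{CSu} showed that this really happens as \(t\to\infty\). Mramor and Sun \cite{MSu} studied the long time limits of that flow in closed three-manifolds, and proved uniqueness at higher multiplicity when the limit is strictly stable. We show that in an analytic metric none of these assumptions is needed.

\begin{thm*}[\textbf{Main result}]
\ \\
Let \(M\) be the flat torus \(\To^3\), or any closed connected real analytic Riemannian three-manifold. Every VMCF \((E_t)_t\) in \(M\) with infinite lifetime converges as \(t\to\infty\). The sets converge in \(L^1\), and their boundaries converge, as measures and in the Hausdorff distance, to a closed immersed surface of constant mean curvature without transversal self-intersections.
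\end{thm*}

The main step is a global gradient inequality, Theorem \ref{GI}. Fix the volume and upper bounds for the perimeter and the genus. Then there are a finite set \(\mathcal C\subset\R\) and constants \(C,\delta>0\) such that \emph{every} smooth set \(E\) with these data satisfies
\[
D\,(1+|\log D|)^{1+\delta}\le C\,\|H-\bar H\|_{L^2(\partial E)},\qquad D=\dist(|\partial E|,\mathcal C).
\]
Since the exponent of the logarithm exceeds one, the trajectories of the flow have finite length. The inequality also holds without the volume constraint. Together with its proof, it gives the following results in every closed analytic three-manifold.
\begin{itemize}
\item A mean curvature flow through singularities which is smooth and of bounded genus at almost every time has a unique limit as \(t\to\infty\), whatever the multiplicity and the stability of the limit (Theorem \ref{MCF}). These hypotheses are modelled on the almost regular flows of Bamler and Kleiner \cite{BK}, which are the flows considered in \cite{MSu}.
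\item Every smooth Mullins--Sekerka flow with infinite lifetime converges (Theorem \ref{MSF}).
\item Closed embedded minimal surfaces of bounded area and genus have uniformly bounded curvature. The same holds for boundaries of constant mean curvature, if either the mean curvature or the enclosed volume is fixed (Theorem \ref{CB}).
\end{itemize}
Choi and Schoen \cite{CSc} proved the curvature bound for minimal surfaces when the Ricci curvature is positive. For general metrics the compactness theory allows necks to pinch, see \cite{Wh,CKM,ABCS,BST}.

\begin{rems*}
\ \\
Infinite lifetime is a hypothesis of the main result. For weak solutions of VMCF the genus can increase when sheets collide, and we do not treat solutions of unbounded genus. The rate of convergence that we obtain is logarithmic, and we do not know the optimal rate.
\end{rems*}

Let us describe the method. Suppose that a surface is almost critical and that its largest neck has size \(r\). We cut out all necks and close the holes with discs, in the spirit of \cite{Si93,CKM}. We then compare the new surface with the finite dimensional analytic family of \cite{Si83}. The necks act on the sheets as point forces, a picture familiar from the gluing constructions of Traizet \cite{Tr} and Kapouleas \cite{Ka}. The forces have size \(r\), and embeddedness implies that they displace the sheets by \(r|\log r|\). The key observation, Lemma \ref{FD}, is that an analytic system cannot balance forces and displacements whose ratio is logarithmic. This lemma tolerates errors of order \(r^2\), so no fine description of the necks is needed.

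Gradient inequalities and bounds for the bubble scale were obtained earlier for certain bubble trees of maps by Topping \cite{To}, Malchiodi, Rupflin and Sharp \cite{MRS} and Rupflin \cite{Ru}. Gradient inequalities with a general integrable modulus go back to Kurdyka \cite{Ku}.

\section{Preliminaries}

\subsection*{Surfaces and energies}

From now on \(M\) is a closed connected real analytic Riemannian three-manifold. We fix a smooth isometric embedding \(M\subset\R^N\) and denote Euclidean balls by \(B(p,\rho)\). Surfaces may be disconnected. The part of an immersed surface in a set means the preimage of that set. We write \(|\Sigma|\) for area and \(|E|\) for volume, and \(\nabla_\tau,\dv_\tau,\Delta_\tau\) for the tangential operators. A unit normal is denoted by \(\nu\); on a boundary it points outwards. The mean curvature is \(H=\dv_\tau\nu\).

The second fundamental form in \(M\) is \(B_\Sigma\). The second fundamental form and the mean curvature vector in \(\R^N\) are \(A\) and \(\mathbf H\). Thus \(|B_\Sigma|\le|A|\le|B_\Sigma|+C\) and \(\mathbf H=-H\nu+O(1)\). For a closed immersed surface, the Gauss--Bonnet theorem and the monotonicity formula \cite[Section 1]{Si93} give
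\begin{gather}
\label{GB}
\int_\Sigma|A|^2=\int_\Sigma|\mathbf H|^2-4\pi\chi(\Sigma),\qquad
|\Sigma\cap B(p,\rho)|\le C\rho^2\int_\Sigma|\mathbf H|^2,\\
\label{lower}
1\le C\rho^{-2}|\Sigma\cap B(p,\rho)|+C\int_{\Sigma\cap B(p,\rho)}|\mathbf H|^2\qquad\text{for }p\in\Sigma .
\end{gather}

\begin{defi}[\textbf{Admissible classes}]
\ \\
Fix \(\Lambda>0\). Among the nonempty smooth closed embedded surfaces \(\Sigma\subset M\) with \(|\Sigma|\le\Lambda\) and \(\chi(\Sigma)\ge-\Lambda\) we consider three classes, each with a multiplier \(\lambda(\Sigma)\).
\begin{itemize}
\item[(V)] The boundaries \(\Sigma=\partial E\) with a fixed volume \(|E|=m\in(0,|M|)\). Here \(\lambda(\Sigma)=\bar H\).
\item[(H)] All boundaries \(\Sigma=\partial E\). Here \(\lambda(\Sigma)=\lambda_0\) is a fixed number, and we put \(m=0\).
\item[(M)] All surfaces. Here \(\lambda(\Sigma)=0\).
\end{itemize}
We set
\[
J(\Sigma)=|\Sigma|-\lambda(\Sigma)(|E|-m)\qquad\text{and}\qquad\eps(\Sigma)=\|H-\lambda(\Sigma)\|_{L^2(\Sigma)},
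\]
so that \(J\) is the area in (V) and (M). A sequence in one of these classes is \emph{almost critical} if \(\eps(\Sigma_j)\to0\).
\end{defi}

In the class (V), every \(\lambda\in\R\) satisfies
\begin{equation}
\label{mult}
|\lambda|\le C\left(1+\|H-\lambda\|_{L^2(\Sigma)}\right).
\end{equation}
Indeed, the sets of volume \(m\) and perimeter at most \(\Lambda\) form a compact subset of \(L^1(M)\) containing no constant function. Hence there are finitely many smooth vector fields such that, for each of these sets, one of the fields has \(\int_E\dv X\ge1\). Now use \(\lambda\int_E\dv X=\int_\Sigma(\dv_\tau X-(H-\lambda)\la X,\nu\ra)\).

By \eqref{GB} and \eqref{mult}, an almost critical sequence has bounded multipliers, bounded \(\int|A|^2\) and bounded area ratios.

\begin{defi}[\textbf{Critical surface}]
\ \\
A \emph{critical surface} is a smooth immersion \(\phi:S\to M\) of a closed surface, with a unit normal \(\nu\), which has constant mean curvature and no transversal self-intersections. Its area measure is \(\phi_\#\Hs\). It \emph{bounds} a set \(E\) of finite perimeter if \(\nabla\chi_E=-\phi_\#(\nu\Hs)\).
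\end{defi}

If the mean curvature is zero, then \(\phi\) covers an embedded minimal surface. This is because two distinct minimal discs which are tangent at a point meet transversally nearby.

\subsection*{Surfaces with square integrable curvature}

We use the compactness theory of Simon \cite{Si93} and M\"uller and \v Sver\'ak \cite{MSv}.

\begin{lemma}[\textbf{Compactness}]
\label{Comp}
\ \\
Given \(\Lambda_1\), there are \(\eta_0\in(0,1)\) and \(C_0\) such that the following hold for closed immersed surfaces \(\Sigma_j\) in \(\R^N\) with \(\int|A|^2\le\Lambda_1\).
\begin{itemize}
\item[(i)] If \(x\in\Sigma_j\) and \(\int_{\Sigma_j\cap B(x,\rho)}|A|^2\le\eta_0\), then a neighbourhood of \(x\) has a conformal parametrization \(\Phi\) by the unit disc, with \(\Phi(0)=x\) and
\[
C_0^{-1}\rho|\zeta-\zeta'|\le|\Phi(\zeta)-\Phi(\zeta')|\le\rho|\zeta-\zeta'| .
\]
\item[(ii)] Let \(Z\) be the set of \emph{concentration points}, that is, the points which have no neighbourhood where \(\int|A|^2\le\eta_0\) for all large \(j\). After passing to a subsequence, \(Z\) is finite and \(\Sigma_j\) converges to a proper immersion \(\phi:S\to\R^N\setminus Z\) in the following sense. There are parametrizations \(\phi_j\) of parts of \(\Sigma_j\) by an exhaustion of \(S\), which converge to \(\phi\) weakly in \(W^{2,2}_{\rm loc}\) and are uniformly bi-Lipschitz near each point. The part of \(\Sigma_j\) in a compact subset of \(\R^N\setminus Z\) is covered by a fixed compact subset of \(S\). The induced metrics are conformal, with locally uniformly bounded factors, to smoothly converging metrics \(\hat g_j\).
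\item[(iii)] If \(\phi\) is minimal and \(K\subset\R^N\setminus Z\) is compact, then
\[
\limsup_j\|A\|_{L^2(\Sigma_j\cap K)}\le\|A\|_{L^2(\phi^{-1}(K))}+C_0\sup_{R>0}\limsup_j\|\mathbf H\|_{L^2(\Sigma_j\cap B(0,R))}.
\]
\end{itemize}
\end{lemma}

For conformal charts of uniform size with bounded conformal factor \(e^{2u}\), and for (ii), see \cite[Theorem 1.2, Proposition 1.3 and Section 3]{SZ}. After decreasing \(\eta_0\) and the disc, \(\|\mathrm D^2\Phi\|_{L^2}\) is small compared with \(e^u\). The lower Lipschitz bound in (i) then follows from the Poincar\'e and Morrey inequalities. Part (iii) is the interior \(W^{2,2}\)-estimate for \(\Delta(\Phi_j-\Phi)=e^{2u_j}\mathbf H_j\), summed over charts with bounded overlap. Notice that the convergence in (ii) is locally uniform and strong in \(W^{1,p}_{\rm loc}\) for \(p<\infty\), but it need not hold in \(C^1\).

Transversal intersections of discs persist under uniformly small perturbations. Therefore a limit of embedded surfaces has no transversal self-intersections.

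\subsection*{Blow-ups and bubbles}

Let \((\Sigma_j)\) be almost critical, \(p_j\to p\) in \(M\) and \(\rho_j\to0\). On \((\Sigma_j-p_j)/\rho_j\) we have \(\mathbf H\to0\) in \(L^2\) on bounded sets. So a subsequence converges, outside a finite set \(Z\), to a minimal immersion into \(T_pM\cong\R^3\). It has no transversal self-intersections, and hence it is a finite covering of a properly embedded minimal surface in \(\R^3\setminus Z\). An isolated singularity of a properly embedded minimal surface of finite total curvature is removable \cite{CSc,Wh}. The closure \(\Gamma\) of the image is thus a complete properly embedded minimal surface of finite total curvature, possibly empty or disconnected, with a multiplicity on each component. This argument is due to Ilmanen \cite{Il} in the context of tangent flows.

We call \(\Gamma\) the \emph{blow-up} along \((p_j,\rho_j)\). If it is not a union of planes, we call it a \emph{bubble of scale} \(\rho_j\). A bubble has \(\int|A|^2\ge8\pi\). In suitable orthonormal coordinates \((x',x_3)\), the surface \(\Gamma\) consists outside a compact set of finitely many graphs
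\begin{equation}
\label{ends}
x_3=\gamma\log|x'|+c+O(|x'|^{-1}),
\end{equation}
and these expansions can be differentiated \cite{Sc}. The flux of the harmonic function \(x_3\) through such an end is \(2\pi\gamma\). Hence the \emph{growth rates} \(\gamma\), counted with multiplicity, have sum zero. For a bubble they do not all vanish, since otherwise \(x_3\) would be bounded and therefore locally constant.

\section{Removal of necks}

In this section we replace an almost critical sequence by a sequence of immersed surfaces whose curvature does not concentrate. The change takes place at the scale of the largest bubble.

\begin{prop}[\textbf{Removal of necks}]
\label{Neck}
\ \\
Let \(\Sigma_j=\partial E_j\) be almost critical in (V) or (H). After passing to a subsequence, there are numbers \(R\) and \(r_j\to0\), convergent sequences of \emph{centres} \(p_j^1,\dots,p_j^I\in M\) and smooth closed immersed surfaces \(\tS_j\) in \(M\) with the following properties.
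\begin{itemize}
\item[(i)] Either \(I=0\), \(r_j=0\) and \(\tS_j=\Sigma_j\), or \(I\ge1\) and \(r_j>0\). In the second case \(|p_j^i-p_j^l|/r_j\to\infty\) for \(i\ne l\), the blow-ups \(\Gamma_i\) along \((p_j^i,r_j)\) exist, and \(\Gamma_1\) is a bubble.
\item[(ii)] The surface \(\tS_j\) is obtained from \(\Sigma_j\) by removing a part inside the balls \(B(p^i_j,4Rr_j)\) and gluing in discs \(\mathcal D_\alpha\), called \emph{caps}. Each cap lies in one of these balls, and has intrinsic diameter at most \(Cr_j\), area at most \(Cr_j^2\) and \(\int|A|^2\le1\). The normal of \(\Sigma_j\) extends over the caps.
\item[(iii)] The caps at \(p^i_j\) correspond bijectively to the ends of \(\Gamma_i\), counted with multiplicity. For every fixed \(R'\) and large \(j\), the part of \(\tS_j\) in \(B(p_j^i,R'r_j)\) lies in a union of disjoint closed discs of \(\tS_j\), one around each cap at \(p^i_j\). After rescaling, such a disc converges outside its cap to a piece of the corresponding end.
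\item[(iv)] The sequence \(\tS_j\) has no concentration points. It converges to a critical surface \(\phi:S\to M\) with mean curvature \(\lambda_\infty=\lim\lambda(\Sigma_j)\), which bounds the \(L^1\)-limit \(E_\infty\) of \(E_j\). The area measures of \(\Sigma_j\) converge to that of \(\phi\).
\end{itemize}
\end{prop}

\begin{proof}
\ \\
We take \(\eta_0\) from Lemma \ref{Comp} with \(\Lambda_1=1+\sup_j\int_{\Sigma_j}|A|^2\). We pass to subsequences without further mention.

\medskip\noindent
\textbf{Step 1.} We choose the scale and the centres. If no subsequence has a bubble, we take the first alternative in (i) and go to Step 3. Otherwise we select a bubble. If a further subsequence has a bubble whose scale is infinitely larger, we select that one next, and so on. In the blow-up of one selected bubble, the smaller ones shrink to points or escape to infinity. So the selected bubbles account for disjoint parts of \(\Sigma_j\), each with \(\int|A|^2\ge4\pi\), and the process stops. Let \((p_j^1,r_j)\) belong to the last bubble. Then
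\begin{equation}
\label{flat}
\text{every blow-up at a scale \(\rho_j\to0\) with \(r_j/\rho_j\to0\) is a union of planes.}
\end{equation}

Suppose that, along a subsequence, there are points \(p_j\) whose distance from the centres chosen so far, divided by \(r_j\), tends to infinity, and that \(\int_{\Sigma_j\cap B(p_j,R'r_j)}|A|^2>\eta_0\) for some fixed \(R'\). Then we add \(p_j\) to the centres. This process also stops, and (i) holds.

\medskip\noindent
\textbf{Step 2.} We construct the caps. Let \(\eta>0\) be small. In Steps 2 and 3 the constants in front of \(\eta\) do not depend on \(\eta\) or \(R\). Rescale by \(r_j\) around \(p^i_j\), and identify the rescaled manifold locally with the limiting tangent space by orthogonal projection. The metrics converge smoothly to the Euclidean one. We use the coordinates of \eqref{ends} for \(\Gamma_i\).

Choose \(R\) so large that the following hold for every \(i\). The concentration points of the rescaled sequence lie in \(\{|x'|<R/2\}\). These points and \(\Gamma_i\cap\{|x'|\le3R\}\) lie in \(\{|x_3|<\eta R\}\). Over \(\{|x'|>R/2\}\), the surface \(\Gamma_i\) consists of graphs of slope at most \(\eta\), on which \(\int|A|^2\le\eta^2\) when counted with multiplicity.

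The part of the limit immersion over \(\{|x'|>R/2\}\) is a union of annuli, each covering an end. On compact subsets of these annuli the normals \(\nu_j\) converge in \(L^2\) and are bounded in \(W^{1,2}\). Hence \(|\nu_j-\nu|^2\to0\) in \(W^{1,1}\). The boxing inequality \(\mathcal H^1_\infty(\{\psi>t\})\le Ct^{-1}\|\psi\|_{W^{1,1}}\) shows that the one-dimensional Hausdorff content of \(\{|\nu_j-\nu|>\eta\}\) tends to zero. So the values of \(|x'|\) on this set have measure tending to zero. By Lemma \ref{Comp}(iii) and the coarea formula, we find \(R_j\in(R,2R)\) such that on the slice \(\Sigma_j\cap\{|x'|=R_j,\ |x_3|\le R\}\)
\[
|x_3|\le2\eta R,\qquad|\nu_j-\nu|\le\eta\qquad\text{and}\qquad\int|A|^2\,\dd\mathcal H^1\le C\eta^2/R .
\]

Each component of the slice is an embedded closed curve on a cylinder, and it covers the circle \(\{|x'|=R_j\}\). It is therefore a graph over this circle. It follows that each annulus covers its end once. Within one annulus the horizontal projection has the same orientation at all points of the slice. Counting preimages, we see that each annulus contains exactly one curve.

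Near such a curve \(\Sigma_j\) is the graph of a function. After scaling the circle to unit radius, the function and its radial derivative have norm at most \(C\eta\) in \(H^2(S^1)\times H^1(S^1)\). By the trace theorem these data have a smooth extension to the disc with \(H^{5/2}\)-norm at most \(C\eta\). This norm controls the \(C^1\)- and \(H^2\)-norms. We remove \(\Sigma_j\cap\{|x'|<R_j,\ |x_3|<R\}\), glue in the graphs of the extensions, and smooth them in a thin inner collar. The number of caps is bounded in terms of \(I\) and the area ratios. So their total \(\int|A|^2\) is at most \(C\eta^2\le1\). This proves (ii) and (iii).

\medskip\noindent
\textbf{Step 3.} We show that \(\tS_j\) has no concentration points if \(\eta\) is small. Otherwise there are \(\rho_j\to0\) and \(p_j\in M\) such that \(\int|A|^2\le\eta_0\) in all balls of radius \(\rho_j\) centred on \(M\), while
\begin{equation}
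\label{conc}
\int_{\tS_j\cap B(p_j,2\rho_j)}|A|^2>\eta_0 .
\end{equation}

Suppose first that \(\rho_j\le Cr_j\). By the choice of the centres, \(p_j\) stays within distance \(Cr_j\) of one of them. By (iii) and Lemma \ref{Comp}(iii), the integral in \eqref{conc} is then at most \(C\eta^2+o(1)\), a contradiction.

Suppose next that \(r_j/\rho_j\to0\). The surfaces \((\tS_j-p_j)/\rho_j\) converge without concentration points. Outside a finite set their limit is also the limit of \((\Sigma_j-p_j)/\rho_j\), so it is totally geodesic by \eqref{flat}. On bounded sets they have \(\|\mathbf H\|_{L^2}\le C\eta+o(1)\). Lemma \ref{Comp}(iii) again bounds the integral in \eqref{conc} by \(C\eta^2+o(1)\).

Thus \(\tS_j\) converges to an immersion \(\phi\) of a closed surface. By (ii),
\[
\|H-\lambda(\Sigma_j)\|_{L^1(\tS_j)}\le C(\eps(\Sigma_j)+r_j)\to0 .
\]
In conformal charts, \(\phi\) is therefore a Lipschitz weak solution of the constant mean curvature system, and hence smooth. It has no transversal self-intersection outside the limits of the centres. Since such intersections are not isolated, it has none at all. The remaining claims hold because \(\Sigma_j\) and \(\tS_j\) differ by area \(O(r_j^2)\).
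\end{proof}

\section{Gradient inequality}

We now prove the estimate on which our convergence results are based.

\begin{thm}[\textbf{Gradient inequality}]
\label{GI}
\ \\
For each admissible class there are a finite set \(\mathcal C\subset\R\) and constants \(C,\delta>0\) such that every \(\Sigma\) in the class satisfies
\begin{equation}
\label{gi}
D\,(1+|\log D|)^{1+\delta}\le C\eps(\Sigma),\qquad\text{where }D=\dist(J(\Sigma),\mathcal C).
\end{equation}
\end{thm}

Here and below, products of a positive power and a logarithm are understood to vanish at zero. We deduce the theorem from its sequential form, which also bounds the size of the necks.

\begin{prop}
\label{Seq}
\ \\
In the situation of Proposition \ref{Neck}, let \(\eps_j=\eps(\Sigma_j)\) and \(J_\infty=\lim J(\Sigma_j)\). There are \(C,\delta>0\) such that, along a subsequence,
\[
r_j^2+|J(\Sigma_j)-J_\infty|\le C\eps_j|\log\eps_j|^{-1-\delta}.
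\]
\end{prop}

\subsection*{A finite dimensional inequality}

In the next lemma \(f\) plays the role of the energy of the sheets, \(a\) of the forces and \(h\) of the displacements. The parameter \(\sigma\) will be \(1/|\log r|\). Treating it as an independent variable makes the problem subanalytic.

\begin{lemma}
\label{FD}
\ \\
Let \(f\) and \(h\) be real analytic near a closed Euclidean ball \(\mathcal B\), with values in \(\R\) and \(\R^k\), respectively. Let \(Q_1,\dots,Q_L\) be linear maps and \(K\ge1\). Call \((y,a,e)\in\mathcal B\times\R^k\times\R\) \emph{admissible} for \((r,\sigma)\in(0,1)^2\) if
\begin{gather}
\label{fd1}
|a|\le Kr,\qquad|h(y)|\le\frac{Kr}{\sigma},\qquad a\cdot h(y)\ge\frac{r^2}{K\sigma},\\
\label{fd2}
|f(y)|\le Kr,\qquad r^2\le e\le Kr,\qquad|Q_ly|\ge r\ \text{ for all }l,\\
\label{fd3}
|\partial_\xi f(y)+a\cdot\partial_\xi h(y)|\le e|\xi|+Kr^2\sum_{l=1}^L\frac{|Q_l\xi|}{|Q_ly|}\quad\text{for all vectors }\xi .
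\end{gather}
There is \(\delta>0\) such that, if \(\sigma\le\delta\) and \(r\le\sigma^{1/\delta}\), every admissible triple satisfies
\begin{equation}
\label{fd4}
r^2+\left|f(y)+\tfrac12a\cdot h(y)\right|\le\sigma^{1+\delta}e .
\end{equation}
\end{lemma}

\begin{proof}
\ \\
We call a set or a function \emph{definable} if it is globally subanalytic, and we use the following facts from \cite{vdDM}. Sets described by first order formulas in definable data are definable. In particular the admissibility relation is definable. A definable family of nonempty sets has a definable selection. A definable function on \((0,c)\) has a convergent Puiseux expansion at \(0\), with finitely many negative powers.

We also use Paw\l ucki's theorem \cite{Pa}, combined with analytic cell decomposition. Let \(u\) be bounded and definable on \(\{0<\sigma<\sigma_0,\ 0<r<r_0(\sigma)\}\), with \(r_0\) positive and definable. Then there is an integer \(p\ge1\) such that \(u(t^p,\sigma)\) extends analytically to a neighbourhood of \((0,\sigma)\) for every sufficiently small \(\sigma>0\).

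\medskip\noindent
\textbf{Step 1.} Fix \(\sigma\), and let \((y,a,e)(r)\) be a definable curve of admissible triples, defined for small \(r\). By the Puiseux expansions, as \(r\to0\),
\[
r\dot y\to0,\qquad\frac ar\to a_0,\qquad\frac hr\to h_0,\qquad\dot h\to h_0
\]
for some vectors \(a_0,h_0\). Moreover \(r|Q_l\dot y|/|Q_ly|\) tends to the leading exponent of \(Q_ly\), which lies in \([0,1]\) by \eqref{fd2}. Taking \(\xi=r\dot y\) in \eqref{fd3} gives
\[
|r\dot f+r^2a_0\cdot h_0|\le KLr^2+o(e).
\]
We have \(f\to0\), and the leading exponent of \(e\) lies in \([1,2]\). Dividing by \(r\) and integrating, we obtain
\begin{equation}
\label{fd5}
\left|f+\tfrac12a\cdot h\right|\le KLr^2+o(e)\qquad\text{as }r\to0 .
\end{equation}

\medskip\noindent
\textbf{Step 2.} Consider the definable function
\[
\vartheta(\sigma)=\limsup_{r\to0}\ \sup\{r^2/e:\ (y,a,e)\text{ is admissible for }(r,\sigma)\},
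\]
with \(\sup\emptyset=0\). We claim that \(\vartheta(\sigma)=o(\sigma)\) as \(\sigma\to0\).

If not, there is \(K'\) such that for each small \(\sigma\) and all \(r<r_0(\sigma)\) some admissible triple has \(e\le K'r^2/\sigma\). Select such triples definably in \((r,\sigma)\). By \eqref{fd5}, \(f=O(r^2)\) for each fixed \(\sigma\). For small \(\sigma\), Paw\l ucki's theorem now gives expansions
\begin{gather*}
y=y_0(\sigma)+\dots,\qquad a=ra_0(\sigma)+\dots,\qquad h=rh_0(\sigma)+\dots,\\
f=r^2f_0(\sigma)+\dots,\qquad Q_ly=r^{\beta_l}c_l(\sigma)+\dots,\quad c_l(\sigma)\ne0 .
\end{gather*}
The dots stand for higher powers of \(r\). The displayed coefficients are definable, and the expansions can be differentiated in \(\sigma\). Take \(\xi=\partial_\sigma y\) in \eqref{fd3}, divide by \(r^2\) and let \(r\to0\). This yields
\[
|f_0'+a_0\cdot h_0'|\le\frac{K'}\sigma|y_0'|+K\sum_l\frac{|c_l'|}{|c_l|}.
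\]
Since \(y_0\) is bounded, \(\sigma y_0'\to0\). Also \(|c_l'|/|c_l|=O(1/\sigma)\). Hence
\begin{equation}
\label{fd6}
\sigma^2(f_0'+a_0\cdot h_0')\to0\qquad\text{as }\sigma\to0 .
\end{equation}

On the other hand, \eqref{fd1} shows that \(a_0\to\bar a\) and \(\sigma h_0\to\bar h\), where \(\bar a\cdot\bar h\ge1/K\). By \eqref{fd5}, \(|f_0+\frac12a_0\cdot h_0|\le KL\), so \(\sigma f_0\to-\frac12\bar a\cdot\bar h\). Differentiating the Puiseux expansions in \(\sigma\), we get \(\sigma^2f_0'\to\frac12\bar a\cdot\bar h\) and \(\sigma^2h_0'\to-\bar h\). The limit in \eqref{fd6} is therefore \(-\frac12\bar a\cdot\bar h\neq0\). This contradiction proves the claim.

\medskip\noindent
\textbf{Step 3.} Since \(\vartheta\) is definable, Step 2 gives \(\delta>0\) with \((1+KL)\vartheta(\sigma)<\sigma^{1+\delta}\) for all small \(\sigma\). Fix such a \(\sigma\). If \eqref{fd4} failed for arbitrarily small \(r\), it would fail along a definable curve, contrary to \eqref{fd5}. Let \(r_1(\sigma)\) be the supremum of those \(\rho\le1\) such that \eqref{fd4} holds for all admissible triples with \(r<\rho\). Then \(r_1\) is positive and definable, so it exceeds a power of \(\sigma\) for small \(\sigma\). The lemma follows after decreasing \(\delta\).
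\end{proof}

\subsection*{Reduction to finite dimensions}

We now show that an almost critical sequence produces admissible triples. The proof has seven steps.

\begin{proof}[Proof of Proposition \ref{Seq}]
\ \\
We take \(j\) large and usually drop this index. Constants may depend on the sequence, but not on \(j\). We write
\[
\lambda=\lambda(\Sigma),\qquad s=|\log r|,\qquad\omega=\eps+r,\qquad e=\eps+r^2s .
\]
Notice that \(\omega^2\le Ce\). Integrals and norms are taken over \(\tS\) unless stated otherwise. On \(\tS\) we put \(w=H-\lambda\) and split \(w=w_0+\sum_\alpha w_\alpha\), where \(w_\alpha=w\chi_{\mathcal D_\alpha}\). Then
\begin{equation}
\label{wb}
\|w_0\|_{L^2}\le\eps,\qquad\|w_\alpha\|_{L^2}\le C,\qquad\|w_\alpha\|_{L^{4/3}}\le Cr^{1/2},\qquad\|w_\alpha\|_{L^1}\le Cr .
\end{equation}

\medskip\noindent
\textbf{Step 1. The reference surface.} Let \(\mathcal N=S\times(-t_0,t_0)\) with \(t_0\) small. We give \(\mathcal N\) the metric pulled back by the local diffeomorphism \(\Psi(x,t)=\exp_{\phi(x)}(t\nu(x))\). The parametrizations \(\phi_j:S\to M\) of \(\tS\) lift to maps into \(\mathcal N\) which converge uniformly to the zero section. They are injective on discs of a fixed size, so the lifts are embeddings. We regard \(\tS\) as a surface in \(\mathcal N\). It separates the top of \(\mathcal N\) from the bottom, and \(\nu\) is the outer normal of the lower region \(\Omega\).

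For a region \(\Omega'\subset\mathcal N\) put \(\mathcal V(\Omega')=|E_\infty|+|\Omega'|-|\{t<0\}|\). Then
\begin{equation}
\label{av}
|\Sigma|=|\tS|+O(r^2)\qquad\text{and}\qquad|E|=\mathcal V(\Omega)+O(r^3).
\end{equation}
To see the second identity, sum \(\chi_\Omega-\chi_{\{t<0\}}\) over the preimages under \(\Psi\), and subtract the result from \(\chi_E-\chi_{E_\infty}\). This gives a uniformly bounded integer valued function on \(M\) which tends to zero in \(L^1\). Its gradient is supported in the balls \(B(p^i,4Rr)\), so the function vanishes outside them.

Let \(\mathcal L=-\Delta_S-|B_S|^2-\mathrm{Ric}(\nu,\nu)\) and \(\mathcal K=\ker\mathcal L\). We extend functions in \(\mathcal K\) to \(\mathcal N\) independently of \(t\). In the class (V) we use the parameter \(z=(\kappa,\lambda')\in\mathcal K\times\R\), near \(z_\infty=(0,\lambda_\infty)\). In the class (H) the parameter is \(z=\kappa\), near \(z_\infty=0\), and \(\lambda'=\lambda_0\) is frozen. The Lyapunov--Schmidt reduction gives graphs \(S_z\subset\mathcal N\) with \(S_{z_\infty}=S\) and
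\begin{equation}
\label{LS}
H_{S_z}-\lambda'=k_z\in\mathcal K .
\end{equation}
After decreasing \(t_0\), the signed distance \(d_z\) from \(S_z\) is jointly analytic in \(z\) and the point of \(\mathcal N\). At \(z_\infty\), its derivative in a direction \(\dot\kappa\in\mathcal K\) equals \(-\dot\kappa\) on \(S\). For these facts see the Appendix. Let \(\Omega_z=\{d_z<0\}\) and
\[
f(z)=|S_z|-\lambda'(\mathcal V(\Omega_z)-m)-J_\infty .
\]
This function is analytic, and \(f(z_\infty)=0\).

We choose \(z=z_j\to z_\infty\) with \(\lambda'=\lambda\) and
\begin{equation}
\label{orth}
\int_{\tS}d_z\,k=0\qquad\text{for all }k\in\mathcal K .
\end{equation}
This is possible by the inverse function theorem. Indeed, as maps from \(\kappa\) to \(\mathcal K^*\), the left sides converge in \(C^1\) to a map with a nondegenerate zero at \(0\).

Write \(d=d_z\) and \(n=\nabla d\), and let \(\pi_z\) be the nearest point projection onto \(S_z\). On \(\tS\) we set
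\[
v=d|_{\tS},\qquad\theta=|\nu-n|,\qquad\text{so that}\qquad\la n,\nu\ra=1-\tfrac12\theta^2,\qquad|\nabla_\tau v|^2=\theta^2-\tfrac14\theta^4 .
\]
Then \(v\to0\) uniformly and \(\theta\to0\) in \(L^4\).

We may assume that each cap \(\mathcal D_\alpha\) converges to a point of \(S\). Let \(\Psi_\alpha^{-1}\) be the local inverse of \(\Psi\) at that point, and let \(p^{i(\alpha)}\) be the centre of the cap. We define the displacements and the forces by
\[
h_\alpha(y)=d_z\big(\Psi_\alpha^{-1}(p^{i(\alpha)})\big),\qquad a_\alpha=\int w_\alpha\la n,\nu\ra,\qquad\text{where }y=(z,p^1,\dots,p^I).
\]
We express the centres in fixed analytic charts, one chart for each distinct limit point. Then \(h=(h_\alpha)\) is an analytic function of \(y\) which does not depend on \(j\). Moreover \(v=h_\alpha+O(r)\) on \(\mathcal D_\alpha\).

\medskip\noindent
\textbf{Step 2. Estimates for the height.} Put \(b=k_z\circ\pi_z\) and \(q=(|B_{S_z}|^2+\mathrm{Ric}(n,n))\circ\pi_z\). We claim that
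\begin{gather}
\label{e1}
\|v\|_{L^2}+\|b\|_{C^1(\mathcal N)}+\|\theta\|_{L^4}^2\le C\omega,\qquad\|v\|_{L^\infty}+|h|\le C(rs+\eps),\qquad|a|\le Cr,\\
\label{e2}
\int\theta^2=a\cdot h+O(\omega^2)\le Ce .
\end{gather}
We have \(\Delta d=\lambda+b-qd+O(d^2)\) and \(\nabla^2d(n,\cdot)=0\). So the identity \(\Delta_\tau v=\Delta d-\nabla^2d(\nu,\nu)-H\la n,\nu\ra\) becomes
\begin{equation}
\label{pde}
-\Delta_\tau v-qv=w\la n,\nu\ra-b+O(v^2+\theta^2).
\end{equation}
Write \(-\Delta_\tau v=\sum_\alpha w_\alpha\la n,\nu\ra+F\) and \(\beta=\|v\|_{L^2}+\|k_z\|_{L^2(S)}\). Since \(\mathcal K\) has finite dimension, \(\|b\|_{C^1}\le C\beta\). Hence
\begin{equation}
\label{Fb}
\|F\|_{L^2}\le C(\eps+\beta+\|\theta\|_{L^4}^2)\to0 .
\end{equation}

On each component of \(S\), the Green functions of the metrics \(\hat g_j\) satisfy \(|G|\le C(1+|\log\dist|)\) and \(|\nabla G|\le C/\dist\), uniformly in \(j\). The measure \(\Delta_\tau v\,\Hs\) is conformally invariant. Thus \(v=v_0+\sum_\alpha v_\alpha\), where \(v_\alpha\) is the Green potential of \(w_\alpha\la n,\nu\ra\Hs\), and \(v_0\) is the potential of \(F\Hs\) plus the componentwise \(\hat g_j\)-average of \(v\). By \eqref{wb} and the H\"older and Hardy--Littlewood--Sobolev inequalities,
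\begin{equation}
\label{green}
\begin{gathered}
\|v_0\|_{L^\infty}\le C(\|F\|_{L^2}+\beta),\qquad\|\nabla_\tau v_0\|_{L^4}\le C\|F\|_{L^2},\\
\|v_\alpha\|_{L^\infty}\le Crs,\qquad\|\nabla_\tau v_\alpha\|_{L^4}\le Cr^{1/2},\qquad|\nabla_\tau v_\alpha|\le\frac{Cr}{\dist(\cdot,\mathcal D_\alpha)} .
\end{gathered}
\end{equation}

Where \(\theta\le1\) we have \(\theta\le2|\nabla_\tau v|\). To treat the rest of the surface, consider \(\psi=\min\{1,(2\theta-1)^+\}\). It vanishes on at least half of each component. The Sobolev--Poincar\'e inequality gives
\[
|\{\theta\ge1\}|\le C\Big(\int|\nabla_\tau\psi|\Big)^2\le C\,|\{\tfrac12<\theta<1\}|\int(1+|A|^2)\le C\int|\nabla_\tau v|^4 .
\]
Therefore
\begin{equation}
\label{th4}
\|\theta\|_{L^4}^2\le C\|\nabla_\tau v\|_{L^4}^2\le C(r+\|F\|_{L^2}^2).
\end{equation}
We insert this in \eqref{Fb} and absorb the quadratic term to get \(\|F\|_{L^2}\le C(\omega+\beta)\).

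Suppose that \(\beta>0\) and \(\omega/\beta\to0\) along a subsequence. Then \(\Delta_\tau v/\beta\) is bounded in \(L^1\), so \(v/\beta\) is bounded in \(W^{1,3/2}\). We may assume that \(v/\beta\to\hat v\) in \(L^2\) and \(k_z/\beta\to\hat k\in\mathcal K\), where \((\hat v,\hat k)\ne0\). By \eqref{wb} and \eqref{th4}, the limit of \eqref{pde} is \(\mathcal L\hat v=-\hat k\). The range of \(\mathcal L\) is orthogonal to \(\mathcal K\), so \(\hat k=0\) and \(\hat v\in\mathcal K\). Then \eqref{orth} gives \(\hat v=0\), a contradiction. Hence
\begin{equation}
\label{Fb2}
\beta+\|F\|_{L^2}\le C\omega,
\end{equation}
and \eqref{e1} follows. Finally,
\[
\int|\nabla_\tau v|^2=\sum_\alpha\int w_\alpha\la n,\nu\ra v+\int Fv=a\cdot h+O(\omega^2),
\]
which gives \eqref{e2}.

\medskip\noindent
\textbf{Step 3. The energy.} Almost every point of \(\Omega\triangle\Omega_z\) lies on the segment from some \(x\in\tS\) to \(\pi_z(x)\). By the area formula,
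\begin{equation}
\label{sd}
|\Omega\triangle\Omega_z|\le C\int|v|\le C\omega\qquad\text{and}\qquad\int_{\Omega\triangle\Omega_z}|d|\le C\int v^2\le C\omega^2 .
\end{equation}
The divergence theorem for the field \(n\) gives
\[
|\tS|-|S_z|-\lambda\big(\mathcal V(\Omega)-\mathcal V(\Omega_z)\big)=\frac12\int\theta^2+\int_{\mathcal N}(\chi_\Omega-\chi_{\Omega_z})(\Delta d-\lambda).
\]
Since \(|\Delta d-\lambda|\le C(\omega+|d|)\), the last integral is \(O(\omega^2)\). With \eqref{av} and \eqref{e2} we obtain
\begin{equation}
\label{energy}
J(\Sigma)-J_\infty=f(z)+\tfrac12a\cdot h(y)+O(\omega^2).
\end{equation}

\medskip\noindent
\textbf{Step 4. Variation of the reference surface.} We show that, for every unit vector \(\xi\) in the \(z\)-variables,
\begin{equation}
\label{varz}
|\partial_\xi f+a\cdot\partial_\xi h|\le Ce .
\end{equation}
Let \(\dot\lambda\) be the \(\lambda'\)-component of \(\xi\), which is zero in the class (H). The function \(\zeta=-\partial_\xi d_z\) has uniformly bounded derivatives and satisfies \(\la\nabla\zeta,n\ra=0\). On \(S_z\) it is the normal velocity of the variation. Differentiating \eqref{LS} gives
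\[
-\Delta_{S_z}\zeta-q\zeta=\dot\lambda+\partial_\xi k_z+O(\omega)\qquad\text{on }S_z .
\]
On \(\tS\), the function \(\Delta_\tau\zeta\) is the tangential trace of \(\nabla^2\zeta\) minus \(H\la\nabla\zeta,\nu-n\ra\). Hence
\[
-\Delta_\tau\zeta-q\zeta=\dot\lambda+\partial_\xi k_z+O(\omega+|v|+\theta+|w|)\qquad\text{on }\tS .
\]
We multiply by \(v\) and integrate. Since \(\partial_\xi k_z\in\mathcal K\) and \(\|v\|_{L^\infty}\|w\|_{L^1}\le Ce\), it follows from \eqref{orth}, \eqref{e1} and \eqref{e2} that
\begin{equation}
\label{t1}
\int v(-\Delta_\tau\zeta-q\zeta)=\dot\lambda\int v+O(e).
\end{equation}

Next we apply the divergence theorem to the fields \(b\zeta n\) and \(d\,n\). By \eqref{sd},
\begin{equation}
\label{t2}
\int b\zeta=\int_{S_z}b\zeta+O(e)\qquad\text{and}\qquad\int v=\mathcal V(\Omega)-\mathcal V(\Omega_z)+O(e).
\end{equation}
On \(\mathcal D_\alpha\) we have \(\zeta=-\partial_\xi h_\alpha+O(r)\). Testing \eqref{pde} with \(\zeta\) and using \eqref{t1} and \eqref{t2}, we find
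\[
\dot\lambda\big(\mathcal V(\Omega)-\mathcal V(\Omega_z)\big)=-a\cdot\partial_\xi h-\int_{S_z}b\zeta+O(e).
\]
If \(\dot\lambda\neq0\), we are in the class (V), and \(\mathcal V(\Omega)=m+O(r^3)\) by \eqref{av}. Since \(\partial_\xi f=\int_{S_z}b\zeta-\dot\lambda(\mathcal V(\Omega_z)-m)\), this proves \eqref{varz}.

In particular \(|\nabla f(z)|\le C\omega\), and \(z_\infty\) is a critical point of \(f\). The classical \L ojasiewicz gradient inequality gives \(\delta_1\in(0,\frac12)\) with
\begin{equation}
\label{loj}
|f(z)|\le C|\nabla f(z)|^{1+\delta_1}\le C\omega^{1+\delta_1}.
\end{equation}
If \(r\le\eps\) along a subsequence, then \eqref{e1}, \eqref{energy} and \eqref{loj} yield \(r^2+|J(\Sigma)-J_\infty|\le C\eps^{1+\delta_1}\), and the proposition is proved. \emph{From now on we assume that \(\eps<r\)}. Thus \(\omega\le2r\).

\medskip\noindent
\textbf{Step 5. Variation of the centres.} Let \(Q_1,\dots,Q_L\) be the linear maps \(y\mapsto p^i-p^{i'}\), for the pairs of distinct centres with the same limit. Let \(\xi=(0,\xi_1,\dots,\xi_I)\) and \(\Xi=\sum_l|Q_l\xi|/|Q_ly|\). We show that
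\begin{equation}
\label{varp}
|a\cdot\partial_\xi h|\le C(e|\xi|+r^2\Xi).
\end{equation}

We first construct a vector field \(X\) on \(M\) with \(X(p^i)=\xi_i\). In each chart we start with the constant vector belonging to its first centre, multiplied by a fixed cut-off function. We then treat the other centres of the chart one at a time. Let \(\ell_i\gg r\) be the distance from \(p^i\) to the centres already treated. We add to the current field the field \((\xi_i-X(p^i))\psi_i\). Here \(\psi_i\) is a radial cut-off function which equals one within distance \(\ell_i/4\) of \(p^i\) and vanishes beyond distance \(\ell_i/2\). There are only \(I\) centres, so we can arrange that \(|\nabla\psi_i|\le C/\ell_i\) and that \(\nabla\psi_i\) is supported in a shell \(W_i\) at distance at least \(\ell_i/C\) from every centre.

By induction, comparing with the nearest centre already treated, each coefficient \(\xi_i-X(p^i)\) is bounded by \(C\min\{|\xi|,\ell_i\Xi\}\). The final field therefore satisfies
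\[
|X|\le C|\xi|\qquad\text{and}\qquad|\nabla X|\le C|\xi|+C\Xi\sum_i\chi_{W_i}.
\]
The part of \(\tS\) in \(W_i\) has area at most \(C\ell_i^2\). By \eqref{e1}, \eqref{green} and \eqref{Fb2}, the integral of \(\theta^2=|\nabla_\tau v|^2+\theta^4/4\) over this part is at most \(Cr^2\). Consequently
\begin{equation}
\label{shell}
\int\theta^2(|X|+|\nabla X|)\le C(e|\xi|+r^2\Xi).
\end{equation}

The balls \(B(p^i,4Rr)\) do not meet the shells. Comparing the first variations of \(\tS\) and \(\Sigma\), we get
\begin{equation}
\label{fv}
\int w\la X,\nu\ra=\int_\Sigma\big(\dv_\tau X-\lambda\la X,\nu\ra\big)+O(r^2|\xi|)=O(e|\xi|).
\end{equation}
Lift \(X\) to \(\mathcal N\) and write \(X=\la X,n\ra n+Y\). On \(\mathcal D_\alpha\) we have \(\la X,n\ra=\partial_\xi h_\alpha+O(r|\xi|)\). So the first summand contributes \(a\cdot\partial_\xi h+O(e|\xi|)\) to the left side of \eqref{fv}. For the second summand we use the identity
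\begin{equation}
\label{ident}
\int w\la Y,\nu\ra=\int\Big((\Delta d-\lambda)\la Y,\nu-n\ra+\tfrac12\theta^2\dv Y-\la\nabla_{\nu-n}Y,\nu-n\ra\Big).
\end{equation}
It holds for every field \(Y\) orthogonal to \(n\), and it is proved in the Appendix. By \eqref{e1}, \eqref{e2} and \eqref{shell}, its right side is \(O(e|\xi|+r^2\Xi)\). This proves \eqref{varp}.

\medskip\noindent
\textbf{Step 6. The forces do not cancel.} We use the embeddedness of \(\Sigma\) to prove that
\begin{equation}
\label{low}
a\cdot h\ge r^2s/C .
\end{equation}
Let \(p=\lim p_j^1\) and \(\phi^{-1}(p)=\{x_1,\dots,x_{k_0}\}\). In this step we only consider the centres which converge to \(p\). Since \(\phi\) has no transversal self-intersections, \(\nu(x_k)=\varsigma_k\mathbf e_3\) for one unit vector \(\mathbf e_3\) and signs \(\varsigma_k\).

Let \(U\subset M\) be a small ball around \(p\) on which \(\Psi\) has local inverses with disjoint images \(U_k\ni(x_k,0)\). We call \(\Psi(\tS\cap U_k)\) the \(k\)-th \emph{sheet}. It is the relative boundary in \(U\) of an open set \(U_k^+\) into which \(\varsigma_k\nu\) points. Fix small coordinate discs \(D_k\subset S\) around \(x_k\) on which the maps \(\phi_j\) are uniformly bi-Lipschitz and whose lifted images lie in \(U_k\).

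Two points of one sheet within distance \(Cr\) of a centre are joined in that sheet by a curve of length \(O(r)\). By Proposition \ref{Neck}(iii), a sheet therefore has at most one cap at each centre. If it has none, its distance from that centre, divided by \(r\), tends to infinity.

\smallskip
\emph{The forces.} Let \(\mathcal D_\alpha\) be a cap at \(p^i\) in the \(k\)-th sheet. We rescale the bound \(\int\theta^4\le Cr^2\) and pass to the limit. It follows that \(|\nu-\varsigma_k\mathbf e_3|^4\) is integrable on the corresponding end of \(\Gamma_i\). Thus we may take \(x_3=\la x,\mathbf e_3\ra\) in \eqref{ends}, and \(\varsigma_k\nu\) is the upward normal of the end. Let \(\gamma_\alpha\) be the growth rate of this end.

On \(\tS\) we have \(-\Delta_\tau x_3=w\la\nu,\mathbf e_3\ra+O(1)\). On the disc around the cap we test this with a cut-off function \(\psi\) at scale \(r\) which equals one on the cap. We obtain \(\int\la\nabla_\tau x_3,\nabla_\tau\psi\ra=\varsigma_ka_\alpha+o(r)\). The left side, divided by \(r\), tends to minus the flux of the end. Hence
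\begin{equation}
\label{flux}
\varsigma_ka_\alpha=-2\pi\gamma_\alpha r+o(r).
\end{equation}

\smallskip
\emph{The order of the sheets.} For each cap in \(D_k\), remove from \(D_k\) a coordinate disc of radius \(C_1r\) which contains the preimage of the corresponding ball \(B(p^i,4Rr)\). These discs are far apart compared with \(r\), so the remaining set \(D_k'\) is connected. Its image lies outside the balls, where \(\tS\) agrees with the embedded surface \(\Sigma\). So the image meets no other sheet. For \(l\ne k\) it is therefore either contained in \(U_l^+\) or disjoint from it. In the first case we write \(k\succ l\). We may assume that this relation does not depend on \(j\). Put
\[
\rk(k)=\#\{l:\ k\succ l\}.
\]

Fix a centre \(p^i\). For a sheet \(k\) with a cap at \(p^i\), write \(\gamma(k)\) for the growth rate of that cap. In the blow-up at \(p^i\), over the exterior of a large disc, \(U_k^+\) converges to the region above the corresponding end. This is because its boundary converges to the end and its inner normal to the upward normal. An end with a larger growth rate eventually lies strictly above an end with a smaller one. Hence
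\begin{equation}
\label{order}
\gamma(k)>\gamma(l)\quad\Longrightarrow\quad k\succ l\ \text{ and }\ l\not\succ k .
\end{equation}

Suppose that \(\gamma(k)>\gamma(l)\) and \(l\succ l'\). If \(l'\) has a cap at \(p^i\), then \eqref{order} gives \(\gamma(l')\le\gamma(l)\), and so \(k\succ l'\). If it has none, then every ball of radius \(Cr\) around \(p^i\) lies on one side of the sheet \(l'\), and again \(k\succ l'\). Since also \(k\succ l\), we conclude that \(\rk(k)>\rk(l)\).

Let \(N_i\) be the number of caps at \(p^i\). The growth rates have sum zero. So if \(N_i>0\), summation over the sheets with a cap at \(p^i\) gives
\begin{equation}
\label{cheb}
T_i:=\sum_k\rk(k)\gamma(k)=\frac1{2N_i}\sum_{k,l}\big(\rk(k)-\rk(l)\big)\big(\gamma(k)-\gamma(l)\big)\ge0 .
\end{equation}
If \(N_i=0\), we put \(T_i=0\). Since \(\Gamma_1\) is a bubble, its growth rates are not all equal, and \(T_1>0\).

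\smallskip
\emph{A test function.} Let \(\ell(x)=\log^+(\rho_0/\max\{|x-p^1|,r\})\), with a small fixed \(\rho_0\). Define \(\varphi=\varsigma_k\rk(k)\,\ell\circ\phi_j\) on \(D_k\), and \(\varphi=0\) elsewhere. By the area ratio bound, \(\|\varphi\|_{L^2}\le C\) and \(\|\nabla_\tau\varphi\|_{L^2}^2\le Cs\). The oscillation of \(\ell\) on each ball \(B(p^i,4Rr)\) is bounded. By \eqref{Fb2} and \eqref{flux},
\[
\int\la\nabla_\tau v,\nabla_\tau\varphi\ra=\sum_\alpha\int w_\alpha\la n,\nu\ra\varphi+\int F\varphi=-2\pi r\sum_i\ell(p^i)T_i+o(rs).
\]
Now \(\ell\ge0\) and \(\ell(p^1)=s+O(1)\). By \eqref{cheb} the right side has absolute value at least \(rs/C\). The Cauchy--Schwarz inequality gives \(\int\theta^2\ge\int|\nabla_\tau v|^2\ge r^2s/C\), and \eqref{low} follows from \eqref{e2}.

\medskip\noindent
\textbf{Step 7. Conclusion.} Take \(\sigma=1/s\), and regard \(f\) as a function of \(y\). By \eqref{e1}, \eqref{varz}, \eqref{loj}, \eqref{varp} and \eqref{low}, the triple \((y,a,Ce)\) is admissible for \((r,\sigma)\), with constants \(C\) and \(K\) independent of \(j\). Since \(r=\exp(-1/\sigma)\), Lemma \ref{FD} applies for large \(j\). Together with \eqref{energy}, it gives
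\[
r^2+|J(\Sigma)-J_\infty|\le Cs^{-1-\delta}(\eps+r^2s).
\]
The term \(Cr^2s^{-\delta}\) can be absorbed on the left. In particular \(r^2\le\eps\), so \(s\ge\frac12|\log\eps|\). The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GI}]
\ \\
Consider first the classes (V) and (H), and notice that \(J\) is bounded. If there is no almost critical sequence, the claim is trivial. Otherwise let \(\mathcal C\) be the set of limits of \(J\) along almost critical sequences. If \(\mathcal C\) were infinite, we could find \(c_j\in\mathcal C\) with \(c_j\to c\) and \(c_j\ne c\). We could then choose \(\Sigma_j\) with \(\eps(\Sigma_j)+|J(\Sigma_j)-c_j|\le|c_j-c|^2\), contrary to Proposition \ref{Seq}. So \(\mathcal C\) is finite.

Suppose that \eqref{gi} fails for some \(\Sigma_j\) with \(C=j\) and \(\delta=1/j\), for every \(j\). Then \((\Sigma_j)\) is almost critical. Along a subsequence, Proposition \ref{Seq} gives \(D_j\le C\eps_j|\log\eps_j|^{-1-\delta}\) with fixed \(C\) and \(\delta\). Hence \(D_j(1+|\log D_j|)^{1+\delta}\le C\eps_j\), a contradiction.

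For \(\Sigma\) in the class (M), let \(\Sigma^t\) be the boundary of its \(t\)-neighbourhood. For small \(t\) it is a double cover of \(\Sigma\), and it belongs to the class (H) with \(\lambda_0=0\) and the bound \(3\Lambda\). As \(t\to0\), we have \(|\Sigma^t|\to2|\Sigma|\) and \(\eps(\Sigma^t)\to\sqrt2\,\eps(\Sigma)\). So the case (M) follows from the case (H).
\end{proof}

\section{The main result}

We now state the main result in its precise form.

\begin{thm}[\textbf{Main Theorem}]
\label{MT}
\ \\
Let \((E_t)_{t\ge0}\) be a VMCF with infinite lifetime in a closed connected real analytic three-manifold \(M\), with \(0<|E_0|<|M|\). There are a critical surface \(\phi:S\to M\), bounding a set \(E_\infty\), and constants \(C,\delta>0\) such that the following hold.
\begin{itemize}
\item[(i)] For \(t\ge2\),
\[
|E_t\triangle E_\infty|+\int_t^\infty\|V_{t'}\|_{L^2(\partial E_{t'})}\,\dd t'\le C(\log t)^{-\delta}.
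\]
\item[(ii)] The area measures of \(\partial E_t\) converge weakly to that of \(\phi\), and \(0\le|\partial E_t|-|S|\le C/t\).
\item[(iii)] \(\partial E_t\to\phi(S)\) in the Hausdorff distance.
\end{itemize}
\end{thm}

We use the standard length estimate for gradient flows in the following form.

\begin{lemma}
\label{Len}
\ \\
Let \(\mathcal E:[0,\infty)\to[0,\infty)\), and let \(g\ge0\) be measurable with \(\int_{t_1}^{t_2}g^2\le\mathcal E(t_1)-\mathcal E(t_2)\) for all \(t_1<t_2\). Suppose that \(\mathcal C\) is finite and that \(D=\dist(\mathcal E,\mathcal C)\) satisfies \(D(1+|\log D|)^{1+\delta}\le Cg\) almost everywhere. Then, with a different constant,
\[
\mathcal E(t)-\mathcal E(\infty)\le C/t\qquad\text{and}\qquad\int_t^\infty g\le C(\log t)^{-\delta}\qquad\text{for }t\ge2 .
\]
\end{lemma}

\begin{proof}
Since \(g\in L^2\), we have \(\mathcal E(\infty)\in\mathcal C\). So \(D=\mathcal E-\mathcal E(\infty)<\frac12\) for large \(t\), and \(D\) is nonincreasing there. Once \(D\) vanishes, so does \(g\). While \(D>0\), we have \(D'\le-g^2\) almost everywhere, and hence
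\[
(1/D)'\ge c\qquad\text{and}\qquad-\big(|\log D|^{-\delta}\big)'\ge\frac{\delta g^2}{D|\log D|^{1+\delta}}\ge cg
\]
for some \(c>0\). Both functions are monotone, so these inequalities can be integrated.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
\ \\
\textbf{Step 1.} The flow preserves the volume and the topology, and \(\frac{\dd}{\dd t}|\partial E_t|=-\eps(t)^2\), where \(\eps(t)=\|V_t\|_{L^2(\partial E_t)}\). So all boundaries lie in one class (V). Theorem \ref{GI} and Lemma \ref{Len} give \(\int_t^\infty\eps\le C(\log t)^{-\delta}\), together with the rate for the perimeter. Since \(|E_{t_1}\triangle E_{t_2}|\le C\int_{t_1}^{t_2}\eps\), the sets converge to some \(E_\infty\), and (i) holds.

\medskip\noindent
\textbf{Step 2.} By \eqref{mult}, \(|\bar H_t|\le C(1+\eps)\). Hence for \(\psi\in C^1(M)\)
\[
\Big|\frac{\dd}{\dd t}\int_{\partial E_t}\psi\Big|=\Big|\int_{\partial E_t}V_t(\psi H_t+\partial_\nu\psi)\Big|\le C\|\psi\|_{C^1}(\eps+\eps^2).
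\]
The right side is integrable in time, so the area measures converge. Proposition \ref{Neck}(iv), applied along times with \(\eps(t_j)\to0\), identifies the limit as the area measure of a critical surface which bounds \(E_\infty\). This proves (ii).

\medskip\noindent
\textbf{Step 3.} By (ii), the distance from the points of \(\phi(S)\) to \(\partial E_t\) tends to zero uniformly. For the converse, call a time \emph{good} if \(\eps(t)\le\eps_0\). If \(\eps_0\) is small, \eqref{lower} gives a uniform lower density bound at good times. Fix a small \(\eta>0\). By (ii), \(\partial E_t\) lies in the \(\eta\)-neighbourhood of \(\phi(S)\) at all large good times. Since \(\eps\) is integrable, each large \(t\) is preceded by a good time \(t'\), with \(t-t'\to0\) as \(t\to\infty\).

Let \(p\in M\) have distance at least \(2\eta\) from \(\phi(S)\), and let \(\varrho(t)\) be its distance in \(M\) from \(\partial E_t\). Then \(\varrho(t')\ge\eta\). Comparison with a geodesic sphere at a nearest point gives \(\varrho'\ge-C/\varrho-|\bar H_t|\) almost everywhere on \(\{0<\varrho\le\eta\}\). So \((\varrho^2)'\ge-C(1+\eps)\) there. It follows that \(\varrho(t)>0\) for large \(t\), uniformly in \(p\). This proves (iii).
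\end{proof}

\subsection*{Other flows}

\begin{thm}[\textbf{Mean curvature flow through singularities}]
\label{MCF}
\ \\
Let \((\mu_t)_{t\ge0}\) be a Brakke flow in \(M\). Suppose that, for almost every \(t\), \(\mu_t\) is the area measure of a smooth closed embedded surface \(\Sigma_t\) with \(\chi(\Sigma_t)\ge-\Lambda\). Then either the flow becomes empty in finite time, or \(\mu_t\) converges as \(t\to\infty\) to the area measure of a closed embedded minimal surface with integer multiplicities.
\end{thm}

\begin{proof}
Suppose that the flow is never empty. Let \(g(t)=\|H\|_{L^2(\Sigma_t)}\). For \(0\le\psi\in C^2(M)\), Brakke's inequality gives
\[
\mu_{t_2}(\psi)-\mu_{t_1}(\psi)\le\int_{t_1}^{t_2}\int_{\Sigma_t}\big(-\psi H^2+|\nabla\psi||H|\big).
\]
Taking \(\psi=1\) and using Theorem \ref{GI} for the class (M), we can apply Lemma \ref{Len} with \(\mathcal E(t)=\mu_t(M)\). Hence \(g\) is integrable. For general \(\psi\), the function \(\mu_t(\psi)-C\|\nabla\psi\|_{L^\infty}\int_0^tg\) is nonincreasing and bounded below. So \(\mu_t\) converges to a measure \(\mu_\infty\).

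Choose smooth times \(t_j\to\infty\) with \(g(t_j)\to0\). We apply Proposition \ref{Neck}(iv) to the boundaries of sufficiently thin neighbourhoods of \(\Sigma_{t_j}\). It shows that \(2\mu_\infty\) is the area measure of a covering of a closed embedded minimal surface. The multiplicities of \(\mu_\infty\) are integers by Allard's compactness theorem.
\end{proof}

In the two-phase Mullins--Sekerka flow, \(V_t\) is the jump across \(\partial E_t\) of the normal derivative of \(u_t\), where \(u_t\) is harmonic in \(M\setminus\partial E_t\) and equals \(H_t\) on \(\partial E_t\). Thus \(\int_{\partial E_t}V_t\psi=-\int_M\la\nabla u_t,\nabla\psi\ra\) for all \(\psi\in H^1(M)\).

\begin{thm}[\textbf{Mullins--Sekerka flow}]
\label{MSF}
\ \\
Every smooth Mullins--Sekerka flow in \(M\) with infinite lifetime and \(0<|E_0|<|M|\) converges in \(L^1\) to a set bounded by a critical surface.
\end{thm}

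\begin{proof}
Let \(g=\|\nabla u_t\|_{L^2(M)}\), so that \(\frac{\dd}{\dd t}|\partial E_t|=-g^2\). The boundaries lie in one class (V). Let \(\bar u\) be the mean of \(u_t\) over \(M\), and put \(\tilde\eps=\|H_t-\bar u\|_{L^2(\partial E_t)}\ge\eps(\partial E_t)\). By \eqref{GB} and \eqref{mult}, the supremum \(\Theta\) of the area ratios of \(\partial E_t\) is at most \(C(1+\tilde\eps^2)\).

The trace inequality of Meyers and Ziemer \cite{MZ} states that \(\int_{\partial E_t}|\psi|\le C\Theta\|\psi\|_{W^{1,1}(M)}\). With \(\psi=(u_t-\bar u)^2\) it gives \(\tilde\eps^2\le C(1+\tilde\eps^2)g^2\). Hence \(\eps(\partial E_t)\le Cg\) whenever \(g\) is small. As the left side of \eqref{gi} is bounded, that inequality holds at all times with \(g\) in place of \(\eps\).

By Lemma \ref{Len}, \(g\) is integrable. So \(\chi_{E_t}\) converges in \(H^{-1}(M)\), and by the perimeter bound also in \(L^1(M)\). Proposition \ref{Neck}(iv) identifies the limit.
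\end{proof}

\subsection*{Curvature of the equilibria}

For exact equilibria, Proposition \ref{Seq} rules out necks altogether.

\begin{thm}[\textbf{Curvature bound}]
\label{CB}
\ \\
For each admissible class there is \(C\) such that \(\sup_\Sigma|B_\Sigma|\le C\) for every \(\Sigma\) in the class with \(\eps(\Sigma)=0\).
\end{thm}

\begin{proof}
Suppose that \(\eps(\Sigma_j)=0\) and \(\sup|B_{\Sigma_j}|\to\infty\). In the classes (V) and (H), Proposition \ref{Seq} gives \(r_j=0\) along a subsequence. So \(\Sigma_j=\tS_j\) has no concentration points. The charts of Lemma \ref{Comp}(i) then have uniform size, and they are uniformly Lipschitz solutions of the constant mean curvature system. Elliptic estimates bound the curvature, a contradiction.

In the class (M), let \(\Sigma_j'\) be the boundary of a neighbourhood of \(\Sigma_j\) so thin that \(\eps(\Sigma_j')(1+\sup|A_{\Sigma_j'}|^2)\to0\). A bubble of scale \(r_j\) would force \(\liminf r_j\sup|A_{\Sigma_j'}|>0\). This is impossible, since \(r_j^2\le\eps(\Sigma_j')\) by Proposition \ref{Seq}. So a subsequence of \(\Sigma_j'\) has no concentration points. If the neighbourhoods are thin enough, the same holds for \(\Sigma_j\), and we conclude as before.
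\end{proof}

In a closed hyperbolic three-manifold, for example, the Gauss equation bounds the area of a minimal surface in terms of its Euler characteristic. The closed embedded minimal surfaces of a given genus therefore have uniformly bounded curvature.

\section{Appendix}

\subsection*{The analytic family}

We justify the properties of \(S_z\) used in Step 1 of the proof of Proposition \ref{Seq}. By Morrey's theorem \cite{Mo}, \(C^{2,\alpha}\)-solutions of analytic elliptic systems of second order are analytic. Hence \(\phi\) is analytic in conformal charts. So are \(\Psi\), the metric of \(\mathcal N\) and the functions in \(\mathcal K\).

Let \(H[u]\) be the mean curvature of the graph \(\{t=u(x)\}\), and let \(\Pi\) be the \(L^2(S)\)-projection onto \(\mathcal K\). The map
\[
(u,\lambda')\mapsto\big(\Pi u,\ (1-\Pi)(H[u]-\lambda')\big)
\]
is analytic near \((0,\lambda_\infty)\) in \(C^{2,\alpha}(S)\times\R\). Its derivative in \(u\) at that point is the isomorphism \((\Pi,\mathcal L)\) onto \(\mathcal K\times(C^{0,\alpha}(S)\cap\mathcal K^\perp)\). The implicit function theorem gives an analytic map \(z\mapsto u_z\) with \(\Pi u_z=\kappa\) and \(k_z=H[u_z]-\lambda'\in\mathcal K\). At \(z_\infty\), its derivative in a direction \(\dot\kappa\) is \(\dot\kappa\). We let \(S_z\) be the graph of \(u_z\).

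It remains to check that \(u_z(x)\) is jointly analytic. Extend \(z\mapsto u_z\) holomorphically to complex \(z\). Then \(U(z,x)=u_z(x)\) is harmonic in the real and imaginary parts of \(z\), and hence
\[
H[U]-\Delta_zU=\lambda'+k_z(x).
\]
The right side is jointly analytic because \(\mathcal K\) has finite dimension. The real and imaginary parts of this equation form an analytic system whose linearization has principal part close to \(-\Delta_S-\Delta_z\). Morrey's theorem shows that \(U\) is analytic. The analyticity of \(d_z\) follows by inverting the normal exponential map of \(S_z\).

\subsection*{A first variation identity}

We prove \eqref{ident}. The field \(T=\la n,\nu\ra Y-\la Y,\nu\ra n\) is tangent to \(\tS\). In its tangential divergence, the terms with derivatives of \(\nu\) cancel by the symmetry of the second fundamental form. What remains is
\[
\dv_\tau T=\la n,\nu\ra\dv Y+\la\nabla_Yn,\nu\ra-\la\nabla_nY,\nu\ra-\la Y,\nu\ra\Delta d .
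\]
Since \(n=\nabla d\) has unit length and \(\la Y,n\ra=0\), we have
\[
\la\nabla_Yn,\nu\ra=\la\nabla_\nu n,Y\ra=-\la\nabla_\nu Y,n\ra\qquad\text{and}\qquad\la\nabla_nY,n\ra=0 .
\]
Together with \(\dv_\tau Y=\dv Y-\la\nabla_\nu Y,\nu\ra\), this gives
\[
\dv_\tau Y=\dv_\tau T+\la Y,\nu\ra\Delta d+\tfrac12\theta^2\dv Y-\la\nabla_{\nu-n}Y,\nu-n\ra .
\]
We integrate over \(\tS\). Since \(\int\dv_\tau T=0\), \(\int\dv_\tau Y=\int H\la Y,\nu\ra\) and \(\la Y,\nu\ra=\la Y,\nu-n\ra\), we obtain \eqref{ident}.

\end{document}
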